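\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\SLE}{\mathrm{SLE}_2}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[Conformal invariance in optimal matching]{Spanning trees and conformal invariance\\ in optimal matching}
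\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60D05, 60J67, 49Q22, 90C05}
\keywords{bipartite matching, optimal transport, uniform spanning tree, loop-erased random walk, SLE}

\begin{document}

\begin{abstract}
We determine how the optimal quadratic matching between two independent samples of $n$ points changes when one point is resampled. In every dimension and for every density, the path along which the matching changes is exactly a loop-erased random walk on a random Laguerre tessellation. For uniform samples in a convex planar domain, we prove that this path has a conformally invariant scaling limit, namely a branch of the continuum uniform spanning tree. We also prove that $n^{5/8+o(1)}$ points change partner. This holds for uniform samples in the square and for a class of unbounded planar samples which includes the Gaussian one.
\end{abstract}

\maketitle

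\section{Introduction}

This paper is about the stability of the optimal matching between two random samples: if one point is resampled, which other points have to change partner? We answer this question for the quadratic cost in the plane. We treat bounded samples, as well as the unbounded ones whose matching cost was studied by Caglioti, Goldman, Pieroni and Trevisan \cite{CGPT}.

We begin with the notation needed for the statements. Let $X_0,X_1,\dots$ and $Y_1,Y_2,\dots$ be independent points of $\R^d$ with common density $\rho$. For $0\le i\le n$ set
\[
 C_i:=\min\Big\{\sum_{k=1}^n|Y_k-X_{\sigma(k)}|^2\ :\ \sigma:\{1,\dots,n\}\to\{0,\dots,n\}\setminus\{i\}\text{ bijective}\Big\},
\]
and let $\sigma_i$ be the minimizer, which is almost surely unique. Thus $\sigma_0$ is the usual optimal matching, and $\sigma_1$ is the optimal matching after $X_1$ has been replaced by the independent copy $X_0$. The pairs which belong to exactly one of these two matchings form an alternating path from $X_0$ to $X_1$. We denote this polygonal curve by $\Gamma_n$ and put
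\[
 N_n:=\#\{k:\sigma_0(k)\ne\sigma_1(k)\}.
\]

The limit of $\Gamma_n$ is built from the Schramm--Loewner evolution. Let $D\subset\R^2$ be bounded, open and convex, and let $z_1,z_2,\dots$ be distinct points of $D$. Starting from $D_0:=D$, define recursively
\begin{equation}\label{defbeta}
 \beta_k:=\text{radial $\SLE$ in $D_{k-1}$ with target $z_k$},\qquad D_k:=D_{k-1}\setminus\beta_k,
\end{equation}
where the starting prime end of $\beta_k$ is sampled from the harmonic measure seen from $z_k$. If $(z_k)$ is dense and avoids two given points $a\ne b$ of $D$, let $\gamma_k$ be the hyperbolic geodesic of $D_k$ from $a$ to $b$. Curves are always compared in the uniform distance modulo reparametrization.

\begin{theorem}\label{thm:limit}
The curves $\gamma_k$ converge in probability to a curve $\Gamma^D_{a,b}$ whose law does not depend on the sequence $(z_k)$. If $\rho$ is the uniform density on $D$, then
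\[
 \Gamma_n\longrightarrow\Gamma^D_{X_0,X_1}\qquad\text{in law as }n\to\infty.
\]
\end{theorem}

\begin{remark}\label{rem:lattice}
Every step of the construction is conformally invariant. Hence a conformal map $\phi:D\to D'$ sends $\Gamma^D_{a,b}$ to a curve with the law of $\Gamma^{D'}_{\phi(a),\phi(b)}$. The proof also shows that $\Gamma^D_{a,b}$ is the scaling limit of the path from $a$ to $b$ in the uniform spanning tree of the square lattice in $D$ with free boundary conditions, the object studied in \cite{Sch,LSW}.
\end{remark}

For unbounded samples we consider densities $\rho=e^{-V}$ on $\R^2$ where $V\in C^1$ satisfies, for some $q,C>0$,
\begin{equation}\label{hypV}
 V(x)\ge\frac1C|x|^q-C\qquad\text{and}\qquad|\nabla V(x)|\le C(1+|x|)^C.
\end{equation}
This class contains the Gaussian and all the planar densities of \cite{CGPT}. Radial symmetry is not required.

\begin{theorem}\label{thm:exponent}
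Let $\rho$ be uniform on $(0,1)^2$, or let $\rho=e^{-V}$ with $V$ as in \eqref{hypV}. Then
\[
 \frac{\log N_n}{\log n}\longrightarrow\frac58\qquad\text{in probability}.
\]
\end{theorem}

The two halves of Theorem \ref{thm:exponent} are Propositions \ref{prop:lower} and \ref{prop:upper}. For the same densities, Theorem \ref{thm:local} shows that at mesoscopic scales the alternating paths converge to a limit which does not depend on $\rho$.

These results rest on an identity which holds for finite $n$. Consider the Laguerre cells
\begin{equation}\label{defcells}
 L_i:=\{y:|y-X_i|^2+C_i\le|y-X_j|^2+C_j\text{ for all }j\},
\end{equation}
their common faces $S_{ij}:=L_i\cap L_j$, and the conductances
\begin{equation}\label{defcond}
 c_{ij}:=\frac1{2|X_i-X_j|}\int_{S_{ij}}\rho\,d\HH^{d-1}.
\end{equation}
They are measurable with respect to the $\sigma$-algebra $\cF_n$ generated by $X_0,\dots,X_n$ and the differences $C_i-C_0$.

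\begin{theorem}\label{thm:exact}
Let $d\ge1$ and let $\rho$ be any Borel probability density. Almost surely each set $e_k:=\{\sigma_i(k):0\le i\le n\}$ has two elements, $Y_k\in S_{e_k}$, and $T:=\{e_1,\dots,e_n\}$ is a spanning tree of $\{0,\dots,n\}$. Moreover, $\sigma_i(k)\ne\sigma_j(k)$ if and only if $e_k$ lies on the path of $T$ from $i$ to $j$. For every spanning tree $t$,
\begin{equation}\label{eq:gibbs}
 \PP(T=t\mid\cF_n)=\frac{\prod_{e\in t}c_e}{\sum_{t'}\prod_{e\in t'}c_e}.
\end{equation}
In particular, given $\cF_n$, the indices of the points $X_i$ visited by $\Gamma_n$ form a loop-erased random walk from $0$ to $1$ for the conductances \eqref{defcond}.
\end{theorem}

\begin{remark}
We do not identify the macroscopic limit of $\Gamma_n$ for non-constant densities. For Gaussian samples, \eqref{eq:gibbs} suggests a loop-erased Ornstein--Uhlenbeck process. Our analysis of the walk is specific to the quadratic cost.
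\end{remark}

\subsection*{Earlier work, heuristics and plan of the proof}
Most of the literature concerns the value of the problem. Its order in the plane was found in \cite{AKT}. The leading constant for the quadratic cost was predicted in \cite{CLPS} and obtained in \cite{AST}, and unbounded samples are treated in \cite{CGPT}. Recent work gives the leading constant for other powers \cite{AGGT}, the constant term of the expansion \cite{Xu}, and the fluctuations \cite{FM,Fe}. About the minimizer, it is known that the displacement is approximated by the solution of a Poisson equation \cite{AGT,GHO}. Such an approximation does not tell which point is matched to which, so it gives no access to $\Gamma_n$.

The idea that this finer structure could be conformally invariant comes from physics. For the dimer model with random weights on bipartite lattices, the simulations of \cite{CFGMPS} show excitations compatible with loop-erased walk and with SLE. Closest to our setting, Caracciolo, Sicuro and Sportiello \cite{CSS} study spanning trees attached to the assignment problem, including their planarity for the quadratic cost, and formulate conjectures about them. We claim no priority for the existence of the tree $T$ or for the prediction of its limit. Two other precursors are important here. Xu \cite{Xu} considered the cells \eqref{defcells} and proved that their masses are uniformly distributed on the simplex. Feng \cite{Fe} used the walk on Laguerre cells, whose Laplacian is the Hessian of the semi-discrete dual problem \cite{KMT}, to study fluctuations of the cost.

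To our knowledge the following points are new.
\begin{itemize}
 \item The identity \eqref{eq:gibbs}, which turns the minimizers of a disordered problem into a weighted spanning tree once the dual variables are fixed.
 \item A proof of conformal invariance for the geometry of a random Euclidean matching.
 \item The exponent $5/8$ and its independence of the density. The growth exponent $5/4$ of loop-erased walk was known on lattices \cite{Ke,Ma}. Our networks are neither periodic nor uniformly elliptic, and we obtain it by a different argument.
\end{itemize}

The mechanism is as follows. With $n$ points $Y_k$ and $n+1$ points $X_i$, each $Y_k$ is tied between two cells, and these $n$ ties determine the $n$ differences $C_i-C_0$. Changing variables from the $Y_k$ to these differences produces exactly the product in \eqref{eq:gibbs}. Next, for the quadratic cost the face $S_{ij}$ is orthogonal to $X_j-X_i$. Hence \eqref{defcond} is the two-point finite volume discretization of $\operatorname{div}(\rho\nabla\,\cdot\,)$, see \cite{EGH}, and the walk looks Brownian wherever $\rho$ is almost constant and the transport is almost a translation. A loop-erased walk which crosses $\sqrt n$ cells should then make about $(\sqrt n)^{5/4}=n^{5/8}$ steps.

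Two difficulties remain. First, we need to control the tessellation at all scales above the typical spacing, also where the density is polynomially small. This is done in Section \ref{sec:flat}. Second, convergence to $\SLE$ comes without a rate and only describes a bounded range of scales. We pass to all scales by negative association. For the upper bound, the key point is that a suitable edge-exchange event depends only on the tree in an annulus (Lemma \ref{lem:exchange}).

\section{Notation and preliminary results}

\subsection{Notation}
From Section \ref{sec:setup} on we take $d=2$, and $\Omega:=\{\rho>0\}$ is either a bounded convex open set or $\R^2$. We write $B_r(z)$ for open discs, $B_r:=B_r(0)$, and $|S|$ for the length of a segment. The symbol $\les$ hides a constant which may depend on $\rho$ and on parameters that have been fixed, but not on $n$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. The space of curves modulo reparametrization is complete and separable.

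\subsection{Spanning trees}
The \emph{spanning tree} of a finite connected network is the random tree with law proportional to the product of the conductances. We use four classical facts, see \cite{Wi,FeMi} and \cite[Chapters 4 and 10]{LP}.
\begin{itemize}
 \item[(T1)] Fix a root. Given the paths from some vertices to the root, the path from another vertex to their union is the loop erasure of the random walk stopped on this union.
 \item[(T2)] If $A_1,\dots,A_m$ are increasing events which depend on disjoint sets of edges, then $\PP(\bigcap A_i)\le\prod\PP(A_i)$.
 \item[(T3)] Conditioning on the state of some edges amounts to contracting or deleting them. If some vertices are identified, the spanning tree of the new network can be coupled as a subset of the original tree.
 \item[(T4)] For a plane network, the edges outside the tree form the spanning tree of the dual network with reciprocal conductances.
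\end{itemize}

\subsection{Conformal maps and SLE}
Let $f,f_n$ be conformal maps of $B_1$ onto uniformly bounded domains. The next three facts can be found in \cite{Po}.
\begin{itemize}
 \item[(C1)] (Gehring--Hayman.) The diameter of a hyperbolic geodesic of $f(B_1)$ is at most a universal constant times the diameter of any curve in $f(B_1)$ with the same endpoints.
 \item[(C2)] If $f_n\to f$ locally uniformly and the sets $\R^2\setminus f_n(B_1)$ are uniformly locally connected, then $f_n\to f$ uniformly on $\overline B_1$.
 \item[(C3)] (Beurling.) For a curve $E\subset f(B_1)$, $\diam f^{-1}(E)\les(\diam E/|f'(0)|)^{1/2}$.
\end{itemize}
Radial $\SLE$ is almost surely a simple curve which ends at its target, meets the boundary only at its starting point, and avoids any other given point \cite{RS,LSW}. Almost surely each of its non-trivial subarcs has Hausdorff dimension $5/4$. This is \cite{Be}, together with the Markov property and the local absolute continuity of the radial and chordal curves. We orient the curves $\beta_k$ from $z_k$ to the boundary.

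We use the extension by Yadin and Yehudayoff of the theorem of Lawler, Schramm and Werner in the following form. The reduction to their formulation is given in Appendix \ref{app}.

\begin{theorem}[\cite{YY}]\label{thm:YY}
Let $G_n$ be finite connected plane networks in $\overline B_1$ with straight edges, each having a vertex at $0$ and a vertex on $\partial B_1$. Assume that the random walk from $0$, stopped on $\partial B_1$, converges in law as a curve to Brownian motion stopped on $\partial B_1$. Then its loop erasure converges in law to radial $\SLE$ in $B_1$ with target $0$ and uniform starting point.
\end{theorem}

\section{The law of the tree}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We condition on the points $X_i$, which are distinct. The difference between the costs of two bijections with the same range is a non-zero linear function of $(Y_k)$. We may therefore assume that every $\sigma_i$ is unique. For $w\in\R^{n+1}$ with $w_0=0$, define $L_i(w)$, $S_{ij}(w)$ and $c_{ij}(w)$ by \eqref{defcells} and \eqref{defcond} with $w$ in place of $C$. Call a pair $(w,\tau)$ \emph{admissible} if $\tau=(\tau_1,\dots,\tau_n)$ lists the edges of a spanning tree of $\{0,\dots,n\}$ and $Y_k\in S_{\tau_k}(w)$ for every $k$.

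\smallskip
\emph{Step 1. There is an admissible pair.} Consider the transport problem with mass $n+1$ at each $Y_k$ and mass $n$ at each $X_i$. The support of an extremal optimal plan is a forest in the complete bipartite graph. A component with $p$ points $Y_k$ and $p'$ points $X_i$ satisfies $(n+1)p=np'$, so there is only one component. The support thus has $2n$ edges. Since $n+1>n$, each $Y_k$ has degree at least two, and hence exactly two. Let $\tau_k$ be the pair of its neighbours. Then $\tau$ is a spanning tree, and complementary slackness provides $w$.

\smallskip
\emph{Step 2. It is unique.} Let $(w,\tau)$ be admissible and fix $i$. Send $k$ to the endpoint of $\tau_k$ which is farther from $i$ in the tree. This is a bijection onto $\{0,\dots,n\}\setminus\{i\}$, and it sends each $k$ to a minimizer of $j\mapsto|Y_k-X_j|^2+w_j$. It is therefore $\sigma_i$, and
\[
 C_i=\sum_k\min_j\big(|Y_k-X_j|^2+w_j\big)-\sum_jw_j+w_i.
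\]
It follows that $w_i=C_i-C_0$ and $\tau_k=e_k$. This proves all the assertions which precede \eqref{eq:gibbs}.

\smallskip
\emph{Step 3. Change of variables.} Fix a labelled tree $\tau$. If $\tau_k=\{i,j\}$, let $s_k$ be the component of $Y_k$ in the direction of $X_j-X_i$, and let $\zeta_k$ be its orthogonal component. The tie $|Y_k-X_i|^2+w_i=|Y_k-X_j|^2+w_j$ reads
\[
 w_j-w_i=2|X_j-X_i|\,s_k+|X_i|^2-|X_j|^2.
\]
The map from $(w_1,\dots,w_n)$ to the increments of $w$ along a spanning tree has determinant $\pm1$. Hence the ties define an affine bijection $(Y_k)\mapsto(w,(\zeta_k))$, under which
\[
 \prod_kdY_k=\prod_{\{i,j\}\in\tau}\frac1{2|X_i-X_j|}\ dw\prod_kd\zeta_k.
\]
By Steps 1 and 2, up to a null set, the event $\{(e_k)=\tau\}$ is the event that $Y_k\in S_{\tau_k}(w)$ for all $k$. Integrating out the $\zeta_k$, we find that for every Borel set $A$,
\begin{equation}\label{eq:joint}
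 \PP\big((C_i-C_0)_i\in A,\ (e_k)=\tau\big)=\int_A\prod_kc_{\tau_k}(w)\,dw.
\end{equation}
Each tree has $n!$ labellings, so \eqref{eq:gibbs} follows. The last assertion is (T1).
\end{proof}

Set $m_i:=\rho(L_i)$, $\mu:=\sum_im_i\delta_{X_i}$ and
\begin{equation}\label{defu}
 u(y):=\max_i\Big(X_i\cdot y-\tfrac12\big(|X_i|^2+C_i-C_0\big)\Big).
\end{equation}
Then $\nabla u=X_i$ inside $L_i$, so $\nabla u$ is the optimal map from $\rho$ to $\mu$. We need the following result.

\begin{proposition}[{\cite[Theorem 2 and its proof]{Xu}}]\label{prop:Xu}
Given $X_0,\dots,X_n$, the vector $(m_i)$ is uniformly distributed on the simplex. Moreover, $\EE[W_2^2(\rho,\mu)]$ equals the expected squared Wasserstein distance between the empirical probability measures of two independent samples of size $n+1$.
\end{proposition}

\begin{remark}
The first assertion can also be read off from \eqref{eq:joint}. By the matrix-tree theorem, the density $n!\sum_t\prod_{e\in t}c_e(w)$ of $w$ is $n!$ times the Jacobian of $w\mapsto(m_1,\dots,m_n)$.
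\end{remark}

In the plane, if $\rho$ has all moments, the expected squared distance between $\rho$ and its empirical measure is $O(n^{-1/2})$ by \cite{FG}. Therefore, with high probability,
\begin{equation}\label{eq:L2}
 \int|\nabla u-\id|^2\rho\le n^{-0.49}.
\end{equation}
For radial densities \cite{CGPT} gives the sharp order, but \eqref{eq:L2} is enough here.

\section{The geometric setup}\label{sec:setup}

\subsection{Meshes}
A \emph{mesh} consists of a convex function $u$ on $\R^2$ which is locally a maximum of finitely many affine functions, together with positive conductances $c_{ij}$. Its \emph{cells} $L_i$ are the maximal two-dimensional sets on which $u$ is affine, and its \emph{sites} $x_i$ are the corresponding gradients. A \emph{side} is an intersection $S_{ij}=L_i\cap L_j$ of positive length.

The \emph{primal network} $G$ has the sites as vertices, and an edge $[x_i,x_j]$ of conductance $c_{ij}$ for each side. The \emph{dual network} $G^*$ has the corners of the cells as vertices and the sides as edges, with conductances $1/c_{ij}$. We identify an edge with its dual. The polygons $\partial u(v)$, where $v$ runs over the corners, are the cells of the Legendre transform of $u$. They have disjoint interiors, and their sides are edges of $G$. Both networks are thus plane graphs with straight edges.

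\begin{definition}
A mesh is \emph{$h$-flat} if $|x-y|\le h$ for all $y\in B_{1/h}$ and $x\in\partial u(y)$, and
\[
 \Big|c_{ij}\frac{|x_i-x_j|}{|S_{ij}|}-1\Big|\le h\qquad\text{whenever }S_{ij}\subset B_{1/h}.
\]
A \emph{good sequence} is a sequence of $h_n$-flat meshes with $h_n\to0$ such that, for some fixed $A$, at most $h_n^{-A}$ cells meet $B_{1/h_n}$.
\end{definition}

\emph{Rescaling} at the point $z$ and the scale $r$ means replacing $u$ by
\begin{equation}\label{rescale}
 u_{z,z',r}(y):=r^{-2}\big(u(z+ry)-rz'\cdot y\big)
\end{equation}
for some $z'\in\R^2$, and multiplying all conductances by a constant. This does not affect the law of the spanning tree.

If $|x'-y|\le h$ for all $y\in\overline B_{2h}(x)$ and $x'\in\partial u(y)$, then $y\mapsto u(y)-x\cdot y$ has an interior minimum on this disc. Thus $x\in\partial u(y)$ for some $y$ with $|x-y|\le h$. Consequently, for an $h$-flat mesh with $h$ small, each of the networks $G$ and $G^*$ has the following property in $B_{1/(2h)}$.
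\begin{itemize}
 \item[(P)] The vertices $x_i$ carry convex polygons $L_i\subset\overline B_h(x_i)$ which tile the region. Two vertices are adjacent if and only if their polygons share a side $S_{ij}$. In that case $x_j-x_i$ is an outer normal of $L_i$ along $S_{ij}$, and the conductance is $(1+O(h))|S_{ij}|/|x_i-x_j|$.
\end{itemize}
For $G^*$, the polygon carried by a corner $v$ is $\partial u(v)$.

The tree $T$ of Theorem \ref{thm:exact} lives on the sides of \eqref{defu} which meet $\Omega$. By (T4), given $\cF_n$, the other sides meeting $\Omega$ form the spanning tree $T^*$ of the dual network. In this network $\partial\Omega$, or the point at infinity, is a single vertex.

\begin{proposition}\label{prop:flat}
The following statements hold on events in $\cF_n$ of high probability.
\begin{itemize}
 \item[(i)] Let $\rho$ be uniform on a bounded convex set $\Omega$. Then $u|_\Omega$ extends to an $n^{-1/30}$-flat mesh, with conductances $|S_{ij}|/|x_i-x_j|$, which has at most $n^2$ cells meeting $B_{n^{1/30}}$.
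 \item[(ii)] Let $\rho$ be as in Theorem \ref{thm:exponent}, and in the case of the square extend the mesh by reflection. Fix $\eps\in(0,1/50)$ and set
 \[
  U_n:=\{z\in\Omega:\rho(z)>\tfrac12n^{-2/5}\},\qquad r_z:=n^\eps(n\rho(z))^{-1/2}.
 \]
 For every $z\in U_n$ and $r\in[r_z,n^{-\eps}]$, the mesh has a rescaling at $(z,r)$ which is $n^{-\eps/100}$-flat. Moreover $|x-z|\le n^{-1/50}$ for all $x\in\partial u(z)$.
\end{itemize}
\end{proposition}

Every sequence of meshes as in (i), or of rescalings as in (ii), is good. Hence an asymptotic bound which holds along all good sequences holds uniformly in $z$ and $r$.

\subsection{Wired trees}
Let $D$ be bounded, open and convex. In $G$ or $G^*$, keep the vertices in $D$, cut the edges leaving $D$ at $\partial D$, and identify all the cut ends to a root. We allow the conductances of the cut edges to be increased arbitrarily. The spanning tree of this network is the \emph{wired tree} in $D$. The \emph{branch} of a vertex is its path to the root, viewed as a curve ending on $\partial D$. Two vertices are \emph{joined inside} if the path between them avoids the root.

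\begin{proposition}\label{prop:wired}
Consider the wired trees in $D$ of the primal networks, or of the dual networks, of a good sequence. Let $z_1,\dots,z_k\in D$ be distinct and let $z_j^n\to z_j$ be vertices. Let $\beta^n_j$ be the branch of $z^n_j$, stopped when it meets the earlier branches, and set $\cK^n:=(\R^2\setminus D)\cup\bigcup_{j\le k}\beta^n_j$.
\begin{itemize}
 \item[(a)] The curves $(\beta^n_j)_{j\le k}$ converge jointly in law to the curves \eqref{defbeta}.
 \item[(b)] For every $\eta>0$ there is $\delta=\delta(\eta,D)>0$ with the following property. If $\{z_j\}$ is $\delta$-dense in $D$ and $n$ is large, then with probability at least $1-\eta$ every branch meets $\cK^n$ before its diameter exceeds $\eta$.
 \item[(c)] If $D=B_R$, then for all $\eps,\theta\in(0,1)$,
 \[
  \limsup_{n\to\infty}\PP(\text{two vertices of $B_{\theta R}$ are not joined inside})\le C_\eps\theta^{\frac34-\eps},
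 \]
 where $C_\eps$ depends only on $\eps$.
\end{itemize}
\end{proposition}

Propositions \ref{prop:flat} and \ref{prop:wired} are proved in Sections \ref{sec:flat} and \ref{sec:wired}.

\begin{remark}\label{rem:couple}
Let $T$ be the spanning tree of any network which agrees with that of the mesh on the edges having an endpoint in $B_R$. By (T3), $T$ can be coupled so that it contains the wired tree in $B_R$. Outside the event in (c), the two trees then have the same path between any two vertices of $B_{\theta R}$, and this path stays in $B_R$.
\end{remark}

\section{Proof of the scaling limits}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Here $\Omega=D$. Passing to subsequences, we may assume that almost surely the event of Proposition \ref{prop:flat}(i) holds for all large $n$. We condition on $\cF_n$ and write $h=n^{-1/30}$. Up to a common factor, the dual conductance of a side is $|X_i-X_j|/|S_{ij}\cap D|$. Hence $T^*$ is a wired tree in $D$ for a good sequence. Put $a:=X_0$ and $b:=X_1$, and choose $a_n$ and $b_n$ in the interiors of $L_0\cap D$ and $L_1\cap D$. Then $a_n\to a$ and $b_n\to b$.

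Fix a dense sequence $(z_j)$ avoiding $a$ and $b$. Given $\eta>0$, take $k$ so large that Proposition \ref{prop:wired}(b) applies to $T^*$. Let $\gamma^n_k$ be the hyperbolic geodesic from $a_n$ to $b_n$ in the simply connected domain $D\setminus\cK^n$.

\smallskip
\emph{Step 1.} We claim that, on the event in (b),
\begin{equation}\label{eq:shadow}
 \dist(\Gamma_n,\gamma^n_k)\les\eta+h.
\end{equation}
Let $f_1,\dots,f_m$ be the edges of the path of $T$ from $0$ to $1$. Let $W_l$ be the union of the cells in the component of $T\setminus\{f_l\}$ which contains $1$, and let $s_l$ be the first time at which $\gamma_k^n$ is in $W_l$. The sets $W_l$ decrease, so $s_1\le\dots\le s_m$.

By duality, $\partial W_l\cap D$ is contained in the union of $S_{f_l}\cap\overline D$ and the branches of $T^*$ issued from its two endpoints. Let $J_l$ be the part of this union outside $\cK^n$. A branch which meets $\cK^n$ stays in it, and $S_{f_l}$ is not an edge of $T^*$. Hence $J_l$ is a path-connected subset of $D\setminus\cK^n$ of diameter at most $2\eta+2h$. It contains $\gamma^n_k(s_l)$.

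The sets $J_l$ and $J_{l+1}$ can be joined through the interior of the cell shared by $f_l$ and $f_{l+1}$. By (C1), the arc of $\gamma^n_k$ between $s_l$ and $s_{l+1}$ has diameter $\les\eta+h$. The same holds for the arcs before $s_1$ and after $s_m$. The part of $\Gamma_n$ between the points $Y$ which lie on $S_{f_l}$ and $S_{f_{l+1}}$ stays within distance $O(h)$ of $J_l$. This proves \eqref{eq:shadow}.

\smallskip
\emph{Step 2.} By Proposition \ref{prop:wired}(a) and the Carath\'eodory kernel theorem, $\gamma^n_k\to\gamma_k$ in law, jointly for finitely many values of $k$. Applying \eqref{eq:shadow} to two large values of $k$ shows that $(\gamma_k)$ is Cauchy in probability. Applying it once more shows that $\Gamma_n$ converges in law to the limit of $(\gamma_k)$.

The same argument applies, for any $a\neq b$, to the square mesh with sites $\delta\Z^2$ and unit conductances as $\delta\to0$. The lattice path does not involve the sequence $(z_j)$, so neither does the law of the limit. This also proves the claim in Remark \ref{rem:lattice}.
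\end{proof}

\begin{theorem}\label{thm:local}
Let $\rho$ be as in Theorem \ref{thm:exponent}. Fix $z\in\Omega$ and $a\ne b$ in $\R^2$, and let $n^{-1/2+\eps}\le r_n\le n^{-\eps}$ for some $\eps>0$. Let $i$ and $j$ be the smallest indices with $z+r_na\in L_i$ and $z+r_nb\in L_j$. Join the points $(Y_k-z)/r_n$ with $\sigma_i(k)\ne\sigma_j(k)$ in the order of the alternating path. This curve converges in law to the scaling limit of the path from $a$ to $b$ in the uniform spanning tree of $\delta\Z^2$.
\end{theorem}

\begin{proof}
Rescale at $(z,r_n)$. By Proposition \ref{prop:flat}(ii) and Remark \ref{rem:couple}, our curve is within $o(1)$ of the corresponding path of the wired tree in $B_R$, except on an event whose probability vanishes as $n\to\infty$ and then $R\to\infty$. With $z_1=a$ and $z_2=b$, that path follows $\beta_1^n$ up to the endpoint of $\beta_2^n$ and then runs backwards along $\beta^n_2$. Since $\beta_1$ is simple, it converges by Proposition \ref{prop:wired}(a) to a limit which does not depend on the good sequence. Letting $R\to\infty$, we obtain convergence to a law which is the same for all good sequences. The square lattice is one of them.
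\end{proof}

\section{Proof of the lower bound}

We first treat a bounded range of scales.

\begin{lemma}\label{lem:rough}
Let $\eps,\delta\in(0,1)$. For all large $K$ the following holds along every good sequence. Let $T$ be the spanning tree of a network which agrees with $G$ in discs whose radii tend to infinity. Then, for large $n$, with probability at least $1-\delta$, no path of $T$ in $B_3$ of diameter at least $1/2$ can be covered by $K^{5/4-\eps}$ discs of radius $1/K$.
\end{lemma}

\begin{proof}
By Remark \ref{rem:couple} we may replace $T$ by the wired tree in a large fixed disc, at the price of a probability $\delta/4$. Choose $z_1,\dots,z_k$ as in Proposition \ref{prop:wired}(b) with $\eta=\delta/10$. On the event in (b), a path of diameter at least $1/2$ lies in $\cK^n$ except for two end pieces of diameter at most $1/10$. It therefore contains a subarc of some $\beta^n_j$ of diameter at least $1/(4k)$.

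By uniform continuity, there are finitely many non-trivial subarcs of $\beta_1,\dots,\beta_k$ such that every subarc of diameter at least $1/(5k)$ contains one of them. Each has dimension $5/4$. So for $K$ large, with probability at least $1-\delta/4$, none of them is covered by $K^{5/4-\eps}$ discs of radius $2/K$. We conclude by Proposition \ref{prop:wired}(a).
\end{proof}

We now iterate, in the spirit of \cite{AB,ABNW}.

\begin{proposition}\label{prop:lower}
Under the assumptions of Theorem \ref{thm:exponent}, for every $\alpha<5/8$ we have $N_n\ge n^\alpha$ with high probability.
\end{proposition}

\begin{proof}
Fix small $\eps,\delta>0$ and then a large integer $K$. We condition on $\cF_n$ and work on the event of Proposition \ref{prop:flat}(ii). Up to an event of probability $\delta$, the points $X_0$ and $X_1$ lie in a fixed compact subset of $\Omega$, and their distance is bounded below. All the squares below lie within distance $o(1)$ of this compact set.

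Set $s_k:=K^kn^{-1/2+2\eps}$, and let $\bar k$ be the last index with $s_k\le n^{-\eps}$. A square of level $k\le\bar k$ is a closed square of the grid $s_k\Z^2$. A \emph{crossing} of such a square $Q$ is a path of $T$ whose first cell meets $Q$ and whose last cell is the only one not contained in the concentric square $3Q$. Put
\[
 m:=\lceil K^{5/4-\eps}\rceil,\qquad\lambda:=m/32.
\]
Call a square of level $k$ \emph{bad} if it has a crossing with fewer than $\lambda^k$ edges. This event is increasing and depends only on the sides contained in $3Q$.

\smallskip
\emph{Step 1.} We show by induction on $k$ that each square is bad with probability at most $\delta$. At level $0$ no square is bad, because the cells are much smaller than $s_0$. Let $Q$ have level $k+1$. By Lemma \ref{lem:rough}, with probability at least $1-\delta/2$, the cells of every crossing of $Q$ meet at least $m$ squares of level $k$. These squares form a connected family, and the crossing contains a crossing of each of them.

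There are at most $CK^2C_1^m$ connected families of $m$ squares of level $k$ which meet $4Q$, where $C$ and $C_1$ are universal. From each family select at least $m/16$ squares $Q'$ such that the squares $3Q'$ are disjoint. By (T2), the probability that some family has at least $m/32$ bad selected squares is at most
\[
 CK^2C_1^m\,2^m\delta^{m/32}\le CK^22^{-m}\le\delta/2,
\]
provided that $\delta\le(4C_1)^{-32}$ and $K$ is large. Outside the two exceptional events, every crossing of $Q$ contains at least $m/32$ edge-disjoint paths with at least $\lambda^k$ edges each. So $Q$ is not bad.

\smallskip
\emph{Step 2.} The cells $L_0$ and $L_1$ lie within distance $o(1)$ of $X_0$ and $X_1$. Hence the path from $0$ to $1$ contains a crossing of any square of level $\bar k$ which meets $L_0$. By Step 1, $N_n\ge\lambda^{\bar k}$ with conditional probability at least $1-\delta$. For $K$ large we have $\lambda\ge K^{5/4-2\eps}$, and thus $\lambda^{\bar k}\gtrsim n^{(1/2-3\eps)(5/4-2\eps)}$. As $\eps$ and $\delta$ are arbitrarily small, the proof is complete.
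\end{proof}

\section{Proof of the upper bound}

Fix $z\in\Omega$, and let $E_r=E_r(z)$ be the set of edges whose side meets $B_r(z)$. For $r\le R$ we define the exchange event
\[
 \cA_z(r,R):=\{T\triangle\{e,f\}\text{ is a spanning tree for some }e\in E_r,\ f\notin E_R\}.
\]
Thus one of the two edges is outside $T$, and its fundamental cycle contains the other one.

\begin{lemma}\label{lem:exchange}
The event $\cA_z(r,R)$ depends only on $T\cap(E_R\setminus E_r)$.
\end{lemma}

\begin{proof}
Contract the edges of $E_R\setminus E_r$ which are in $T$ and delete those which are not. The resulting multigraph $H$ depends only on $T\cap(E_R\setminus E_r)$. Its edges are of two types, inner (in $E_r$) and outer (not in $E_R$). The remaining edges of $T$ form a spanning tree of $H$, and $\cA_z(r,R)$ says that one of its fundamental cycles contains edges of both types.

This is equivalent to the existence of a simple cycle of $H$ with edges of both types, which is a property of $H$ alone. Indeed, suppose that each fundamental cycle has a single type. Every simple cycle is a sum modulo $2$ of fundamental cycles, so its inner edges form a subgraph with even degrees. Such a subgraph of a simple cycle is empty or is the whole cycle.
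\end{proof}

\begin{lemma}\label{lem:arm}
On the event of Proposition \ref{prop:flat}(ii), for $n$ large, $z\in U_n$ and $r_z\le R\le n^{-\eps}$ with $\overline B_R(z)\subset\Omega$,
\[
 \PP(\cA_z(r_z,R)\mid\cF_n)\les(r_z/R)^{\frac34-2\eps}.
\]
\end{lemma}

\begin{proof}
All probabilities are conditional on $\cF_n$. Let $K$ be a large constant and $r_z\le r\le R/K$. Rescale at $(z,Kr)$. Suppose that $e$ and $f$ realize $\cA_z(r,Kr)$. If $e\notin T$, the endpoints of $e$ lie in $B_{2/K}$ and the path of $T$ between them contains $f$, so it leaves $B_{1/2}$. If $e\in T$, the same is true of the dual edge and $T^*$.

Conditioning on $T\setminus E_{Kr}$ does not alter the primal or dual edges having an endpoint in $B_{1/2}$. By (T3), Remark \ref{rem:couple} and Proposition \ref{prop:wired}(c), applied to both networks, we get for $K$ and then $n$ large
\[
 \PP\big(\cA_z(r,Kr)\mid T\setminus E_{Kr}\big)\le2C_\eps(4/K)^{\frac34-\eps}+o(1)\le K^{-\frac34+2\eps}.
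\]
Clearly $\cA_z(r,R)\subset\cA_z(r,Kr)\cap\cA_z(Kr,R)$. By Lemma \ref{lem:exchange}, the last event is determined by $T\setminus E_{Kr}$. Hence
\[
 \PP(\cA_z(r,R))\le K^{-\frac34+2\eps}\,\PP(\cA_z(Kr,R)),
\]
and the claim follows by iteration.
\end{proof}

\begin{proposition}\label{prop:upper}
Under the assumptions of Theorem \ref{thm:exponent}, for every $\alpha>5/8$ we have $N_n\le n^\alpha$ with high probability.
\end{proposition}

\begin{proof}
Let $I_z$ be the indicator that the path of $T$ from $0$ to $1$ uses an edge of $E_{r_z}(z)$.

\smallskip
\emph{Step 1. Reduction to the bulk.} The expected number of $k$ with $\rho(Y_k)<n^{-2/5}$ is at most
\[
 n\,(n^{-2/5})^{15/16}\int\rho^{1/16}\les n^{5/8}.
\]
By \eqref{hypV}, $|\nabla V|\les(\log n)^C$ within distance $1$ of $U_n$. So in both cases $\rho$ is almost constant on $B_{2r_z}(z)\cap\Omega$ for $z\in U_n$. For each remaining $k$ we therefore have
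\[
 \int_{U_n}r_z^{-2}\,\mathbf 1_{\{|z-Y_k|<r_z\}}\,dz\gtrsim1.
\]
Since $n\rho(z)r_z^2=n^{2\eps}$, Bernstein's inequality on dyadic squares shows that, with high probability, each disc $B_{r_z}(z)$ with $z\in U_n$ contains $\les n\rho(z)r_z^2$ points $Y_k$. As $Y_k\in S_{e_k}$, we obtain with high probability
\begin{equation}\label{eq:count}
 N_n\les n^{\frac58+\eps}+\int_{U_n}n\rho(z)I_z\,dz.
\end{equation}

\smallskip
\emph{Step 2. The bulk.} Condition on $\cF_n$ and choose interior points $a'$ of $L_0\cap\Omega$ and $b'$ of $L_1\cap\Omega$. Set
\[
 \Delta(z):=\dist(z,\{a',b'\}\cup\partial\Omega),\qquad R:=\min(n^{-\eps},\Delta(z)/2).
\]
A generic curve from $a'$ to $b'$ in $\Omega\setminus\overline B_R(z)$ gives a path of the network from $0$ to $1$ which avoids $E_R$. If an edge $e$ lies on the path of $T$ from $0$ to $1$, then some edge $f$ of this other path reconnects $T\setminus\{e\}$. Thus, when $R\ge r_z$, the event $\{I_z=1\}$ is contained in $\cA_z(r_z,R)$. By Lemma \ref{lem:arm}, or trivially when $R<r_z$,
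\[
 \EE[I_z\mid\cF_n]\les n^{3\eps}(n\rho(z))^{-3/8}\big(1+\Delta(z)^{-3/4}\big).
\]
The conditional expectation of the integral in \eqref{eq:count} is therefore at most a constant times
\[
 n^{\frac58+3\eps}\int_\Omega\rho^{5/8}\big(1+\Delta^{-3/4}\big)\les n^{\frac58+3\eps}.
\]
Markov's inequality concludes the proof.
\end{proof}

\section{Flatness of the mesh}\label{sec:flat}

We propagate flatness from large to small scales, as in \cite{GHO,HMO}. Since we can afford to lose a small power of $n$, the following rough one-step estimate is enough.

\begin{lemma}\label{lem:step}
There is $C_0\ge1$ such that for every $\theta\in(0,1/8)$ the following holds when $M$ is small enough. Let $u$ be convex with $|x-y|\le M$ for all $y\in B_1$ and $x\in\partial u(y)$. Assume that
\begin{equation}\label{eq:data}
 \Big|\int_{B_1}\varphi(\nabla u)-\int\varphi\Big|\le M^4\Lip\varphi\qquad\text{for all $\varphi$ supported in }B_{1/2}.
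\end{equation}
Then there is $b$ with $|b|\le M$ such that $|x-y-b|\le C_0\theta M$ for all $y\in B_\theta$ and $x\in\partial u(y)$.
\end{lemma}

\begin{proof}
Put $\xi:=\nabla u-\id$ and $s:=M/\theta$. Let $\chi_r$ be a smooth radial mollifier supported in $B_r$, and set $b:=\chi_{1/8}*\xi(0)$.

\smallskip
\emph{Step 1. Scales above $s$.} Let $\Phi$ be the radial solution of $\Delta\Phi=\chi_s-\chi_{1/8}$ which vanishes outside $B_{1/8}$. It satisfies $|D^k\Phi(y)|\les(s+|y|)^{-k}$ for $k=2,3$. For $z\in B_\theta$ and a unit vector $e$, put $\varphi:=\partial_e\Phi(\cdot-z)$. Since $\xi$ is a gradient,
\[
 e\cdot(\chi_s*\xi-\chi_{1/8}*\xi)(z)=\int\xi\cdot\nabla\varphi=\int_{B_1}\big(\varphi(\nabla u)-\varphi\big)+O(M^2/s).
\]
By \eqref{eq:data}, this is $O(M^4/s^2+M^2/s)=O(\theta M)$. The function $\chi_{1/8}*\xi$ is $O(M)$-Lipschitz on $B_\theta$. Hence $|\chi_s*\xi(z)-b|\le C\theta M$ with $C$ universal.

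\smallskip
\emph{Step 2. Scales below $s$.} It remains to show that the oscillation of $\partial u-\id$ on $B_s(z)$ is at most $\theta M$ for small $M$. If not, take counterexamples $u_k,z_k$ with $M_k\to0$, and rescale them by \eqref{rescale} with $z=z'=z_k$ and $r=M_k$. Up to constants and a subsequence, they converge locally uniformly to a convex function $v$ on $\R^2$ with $|\nabla v-\id|\le1$. The gradients converge almost everywhere. After rescaling, the error in \eqref{eq:data} is $M_k\Lip\varphi$, so $\nabla v$ preserves the Lebesgue measure.

For a Borel set $E$, the sets $(\nabla v)^{-1}(\partial v(E))$ and $E$ differ by a null set, because almost no point belongs to two subdifferentials. Thus $|\partial v(E)|=|E|$, and $v$ is an entire Alexandrov solution of $\det D^2v=1$. By J\"orgens' theorem (see \cite[Chapter 4]{Fi}), $v$ is a quadratic polynomial. The bounded map $\nabla v-\id$ is then constant. Since $v$ is $C^1$, the subdifferentials converge locally uniformly, which is a contradiction.
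\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
We work on the event \eqref{eq:L2}.

\smallskip
\emph{Step 1. Proof of (i).} The function $u-|y|^2/2$ is Lipschitz on $\Omega$ with constant $\diam\Omega$. Normalize it to have mean zero. By the Poincar\'e inequality and \eqref{eq:L2}, the fourth power of its supremum norm on $\Omega$ is $\les n^{-0.49}$. So this norm is at most $\delta:=n^{-1/10}$. The difference between the $i$-th affine function in \eqref{defu} and $|y|^2/2$ is maximal at $X_i\in\Omega$. Hence $u\le|y|^2/2+\delta$ on all of $\R^2$. Set
\[
 \tilde u(y):=\max\Big(u(y),\ \max_{p\in\sqrt\delta\Z^2}\big(p\cdot y-|p|^2/2\big)-2\delta\Big).
\]
Then $\tilde u=u$ on $\overline\Omega$, and $|\tilde u-|y|^2/2|\le3\delta$ everywhere. If $x\in\partial\tilde u(y)$, the inequality $\tilde u(x)\ge\tilde u(y)+x\cdot(x-y)$ gives $|x-y|^2\le12\delta$. This proves (i).

\smallskip
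We turn to (ii). For the square, we add to \eqref{defu} all the images of the $X_i$ under the group generated by the reflections in the sides, with the same constants $C_i$. This does not change $u$ on the square. In the rest of the proof we then read $\rho\equiv1$, and $\mu$ denotes the reflected measure. In both cases $\nabla u$ sends $\rho$ to $\mu$, and $\log\rho$ is $O((\log n)^C)$-Lipschitz within distance $1$ of $U_n$.

\smallskip
\emph{Step 2. A first bound.} Let $t:=n^{-1/50}$. Suppose that $\dist(y,U_n)\le n^{-\eps/2}$, $x\in\partial u(y)$ and $|x-y|\ge t$. By monotonicity,
\[
 (\nabla u(y')-y')\cdot(y'-y)\ge(x-y)\cdot(y'-y)-|y'-y|^2.
\]
So $|\nabla u-\id|\gtrsim t$ on the disc of radius $t/16$ centred at $y+t(x-y)/(4|x-y|)$. Then \eqref{eq:L2} gives $t^4n^{-2/5}\les n^{-0.49}$, which is false for large $n$. Therefore $|x-y|\le n^{-1/50}$ at all such $y$.

\smallskip
\emph{Step 3. The data.} By Proposition \ref{prop:Xu}, the $m_i$ are distributed as independent standard exponential variables divided by their sum, independently of the $X_i$. By Bernstein's inequality and a union bound, with high probability
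\begin{equation}\label{eq:boxes}
 |\mu(Q)-\rho(Q)|\le n^{-\eps/3}\rho(Q)
\end{equation}
for all dyadic squares $Q$ of side at most $1$ with $n\rho(Q)\ge n^\eps$.

Let $z\in U_n$, $s\in[r_z,n^{-\eps/2}]$ and $|z'-z|\le n^{-\eps/2}$. Put $v:=u_{z,z',s}$, and assume that $|\partial v-\id|\le1/4$ on $B_1$. By monotonicity, $\nabla v$ sends no point outside $B_1$ into $B_{1/2}$. So, for $\varphi$ supported in $B_{1/2}$,
\[
 \int_{B_1}\varphi(\nabla v(y))\frac{\rho(z+sy)}{\rho(z)}\,dy=\frac1{s^2\rho(z)}\int\varphi\Big(\frac{x-z'}s\Big)\,d\mu(x).
\]
We evaluate the right-hand side by \eqref{eq:boxes} on squares of side comparable to $n^{-\eps/3}s$. As $\rho/\rho(z)=1+O(n^{-\eps/3})$ on the regions involved, we get
\begin{equation}\label{eq:datav}
 \Big|\int_{B_1}\varphi(\nabla v)-\int\varphi\Big|\les n^{-\eps/3}\Lip\varphi.
\end{equation}

\smallskip
\emph{Step 4. Iteration.} Set $s_j:=\theta^jn^{-\eps/2}$ and $M_j:=C_0^jn^{-\eps/20}$. Choose $\theta=\theta(\eps)$ so small that $M_j\le n^{-\eps/40}$ whenever $s_j\ge1/n$. We claim that, as long as $s_j\ge r_z$, there is $z_j'$ such that $|\partial u_{z,z'_j,s_j}-\id|\le M_j$ on $B_1$.

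For $j=0$ this holds with $z_0'=z$ by Step 2. If it holds for $j$, then \eqref{eq:datav} implies \eqref{eq:data}, because $M_j^4\ge n^{-\eps/5}$. Lemma \ref{lem:step} gives the claim for $j+1$, with $|z'_{j+1}-z'_j|\le M_js_j$. In particular $|z_j'-z|\le n^{-\eps/2}$ throughout.

Finally let $r\in[r_z,n^{-\eps}]$ and $h:=n^{-\eps/100}$. Take the last $j$ with $s_j\ge r/h$. On $B_{1/h}$, for $n$ large,
\[
 |\partial u_{z,z_j',r}-\id|\le\frac{n^{-\eps/40}}{\theta h}\le h.
\]
The condition on the conductances follows from \eqref{defcond}, since $|\rho/\rho(z)-1|\le h$ on $B_{r/h}(z)$.
\end{proof}

\section{The wired tree}\label{sec:wired}

\subsection{The random walk}
The next lemma is close to results of \cite{GJN,BG} on orthogonal tilings, and its proof follows the same ideas. We include it because a site need not lie in its own cell.

\begin{lemma}\label{lem:walk}
Consider the primal or dual networks of $h$-flat meshes with $h\to0$, and start the random walk at vertices which converge to a point $z$. The walk can be coupled with a Brownian motion from $z$ so that, after a change of time, their distance up to the exit from any fixed bounded set tends to $0$ in probability.
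\end{lemma}

\begin{proof}
It is enough to show that, for each fixed $s$, the exit point from the disc of radius $s$ around the starting vertex is asymptotically uniform on the circle, locally uniformly in that vertex. Indeed, the successive exit points can then be coupled with those of Brownian motion, and we let $s\to0$. After rescaling, we may take $s=1$ and the starting vertex $x_0=0$. We only use (P). Write $d_{ij}:=|x_j-x_i|$ and $\nu_{ij}:=(x_j-x_i)/d_{ij}$.

\smallskip
\emph{Step 1. Two estimates along lines.} Let $e$ be a coordinate vector. Almost every segment $\ell$ which crosses $[-2,2]^2$ in the direction $e$ meets a sequence of adjacent polygons. By orthogonality, the sum of $d_{ij}|\nu_{ij}\cdot e|$ over the sides crossed by $\ell$ telescopes, and it is at most $5$. A side inside the square is crossed by a set of segments of measure $|S_{ij}||\nu_{ij}\cdot e|$. Integrating over $\ell$ and summing over the two directions gives
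\begin{equation}\label{eq:line1}
 \sum_{S_{ij}\subset[-2,2]^2}|S_{ij}|\,d_{ij}\les1.
\end{equation}
Let $g$ vanish at the vertices outside $B_1$, view it as constant on each polygon, and put $\cE(g):=\sum c_{ij}(g_i-g_j)^2$. By Cauchy--Schwarz, $\max_\ell g^2$ is at most $5\sum(g_i-g_j)^2/(d_{ij}|\nu_{ij}\cdot e|)$, where the sum runs over the sides crossed by $\ell$. Hence
\begin{equation}\label{eq:line2}
 \int\max_\ell g^2\,d\ell\les\cE(g).
\end{equation}

\smallskip
\emph{Step 2. The Dirichlet problem.} Let $v$ be a harmonic polynomial. Let $f$ be discrete harmonic at the vertices in $B_1$ and equal to $v$ at the others, and set $g_i:=f_i-v(x_i)$. By (P),
\[
 c_{ij}\big(v(x_j)-v(x_i)\big)=\int_{S_{ij}}\nabla v\cdot\nu_{ij}+O(h|S_{ij}|).
\]
The total flux of $\nabla v$ out of each polygon is zero. Therefore, by \eqref{eq:line1},
\[
 \cE(g)=\sum c_{ij}\big(v(x_j)-v(x_i)\big)(g_i-g_j)\les h\sum|S_{ij}||g_i-g_j|\les h\,\cE(g)^{1/2}.
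\]
So $\cE(g)\les h^2$. Suppose that $g_0=2t$ with $t\ge Ch$ and $C$ large. By the maximum principle, there is a path from $0$ to the complement of $B_1$ on which $f\ge f_0$. Since $v$ is locally Lipschitz, $g\ge t$ on an initial part of this path of diameter $\gtrsim t$. The union of the corresponding polygons is connected, so one of its two projections has length $\gtrsim t$. By \eqref{eq:line2}, $t^3\les h^2$.

Applying this to $\pm v$ gives $|f_0-v(0)|\les h^{2/3}$. Taking for $v$ the real and imaginary parts of $z^k$, we see that the non-constant Fourier coefficients of the exit law tend to zero.
\end{proof}

By Lemma \ref{lem:walk} and rescaling, there are universal $c,C_1>0$ such that for $C_1h\le s\le1/2$, the walk from $x\in B_{1/(4h)}$ traces a loop around $B_{2s}(x)$ before leaving $B_{4s}(x)$ with probability at least $c$. Such a loop meets every unbounded connected set $\cK$ which meets $B_{2s}(x)$. The strong Markov property then gives, for $C_1h\le s\le t\le1/2$ and a smaller $c$,
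\begin{equation}\label{eq:beurling}
 \PP_x(\text{leave $B_t(x)$ before meeting }\cK)\les
 \begin{cases}
  (s/t)^c&\text{if }\dist(x,\cK)\le s,\\
  e^{-ct/s}&\text{if }\dist(\cdot,\cK)\le s\text{ on }B_t(x).
 \end{cases}
\end{equation}
Increasing the conductances of cut edges only gives the walk additional chances to stop next to $\partial D$. So it preserves \eqref{eq:beurling} when $\cK\supset\R^2\setminus D$.

\subsection{Convergence and estimates for the branches}
Parts (a) and (b) follow the scheme of \cite{Sch}.

\begin{proof}[Proof of Proposition \ref{prop:wired}]
\emph{Step 1. Proof of (a).} We argue by induction on $k$. By Skorokhod's theorem we may assume that $\beta_j^n\to\beta_j$ almost surely for $j<k$. Let $f_n$ map $B_1$ conformally onto $D^n:=D\setminus\bigcup_{j<k}\beta_j^n$ with $f_n(0)=z^n_k$ and $f_n'(0)>0$. Define $f$ in the same way for $D_{k-1}$ and $z_k$. Each $\beta_j$ is simple, and it meets $\partial D$ and the earlier curves only at its endpoint. So the complements of the $D^n$ are uniformly locally connected. By the kernel theorem and (C2), $f_n\to f$ uniformly on $\overline B_1$.

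By (T1), $\beta_k^n$ is the loop erasure of the walk stopped on $\partial D^n$. We claim that the image of this walk under $f_n^{-1}$ converges to Brownian motion in $B_1$. Up to the exit from $B_{1-\delta}$, this follows from Lemma \ref{lem:walk} and the conformal invariance of Brownian motion. At that time the walk is close to $\partial D^n$ when $\delta$ is small. By \eqref{eq:beurling} the rest of the walk has small diameter with probability close to one, and by (C3) so does its image. This proves the claim.

Replace the images of the edges by nearby non-crossing polygonal arcs, subdivided into edges in series with the same total resistance. This does not change the law of the loop erasure. It only adds to the walk excursions along single edges, whose diameters tend to zero by (C3). Theorem \ref{thm:YY} now applies, and mapping back by $f_n$ proves (a).

\smallskip
\emph{Step 2. Proof of (b).} Let $\delta=2^{-j_0-1}$, and let $J$ be the last index with $2^{-J}\ge C_2h$, where $C_2$ is a large constant. For $j_0<j\le J$ choose a set $Z_j$ of $O(4^j)$ vertices such that every point of $D$ is within $2^{-j}$ of $Z_j\cup\partial D$. Let $Z_{J+1}$ be the set of all vertices in $D$, whose cardinality is polynomial in $2^J$. Put $\cK_{j_0}:=\cK^n$, and let $\cK_j$ be the union of $\cK_{j-1}$ and the branches of $Z_j$.

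By (T1) and \eqref{eq:beurling}, the path from a given vertex of $Z_{j+1}$ to $\cK_j$ has diameter larger than $2^{-j/2}$ with probability $\les\exp(-c2^{j/2})$. The sum of these probabilities over all vertices and all $j\ge j_0$ is at most $\eta$ if $j_0$ and $n$ are large. Outside these events, every branch reaches $\cK^n$ within diameter $\sum_{j\ge j_0}2^{-j/2}\le\eta$.

\smallskip
\emph{Step 3. Proof of (c): reduction to one branch.} We may assume that $R=1$ and $\theta<1/100$. Let $\beta^n$ be the branch of the vertex nearest to $0$. Let $q_n$ be the maximum, over the vertices in $B_{3\theta}$, of the probability that an independent walk reaches $\partial B_1$ before it hits a vertex of $\beta^n$ in $B_1$.

Let $J$ be the last index with $2^{-J}\theta\ge C_2h$. For $0\le j\le J$ choose a set $Z_j$ of $O(4^j)$ vertices of the disc $O_j:=B_{\theta(1+2^{-j/2})}$ which is $2^{-j}\theta$-dense in it. Let $Z_{J+1}$ be the set of all vertices of $B_\theta$. Define $\cK_j$ as in Step 2, starting from $\cK_{-1}:=\beta^n\cup(\R^2\setminus B_1)$. Say that a vertex of $Z_j$ \emph{escapes} if its branch first meets $\cK_{j-1}$ on $\partial B_1$. If no vertex escapes, all the vertices of $B_\theta$ are joined inside to $\beta^n$.

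For a vertex of $Z_j$ with $j\ge1$ to escape, its walk must first leave $O_{j-1}$ without meeting $\cK_{j-1}$. It must then reach $\partial B_1$ before $\beta^n$. By \eqref{eq:beurling} and the strong Markov property, the conditional probability of this is $\les\exp(-c2^{j/2})\,q_n$. For $j=0$ it is at most $q_n$. Summing, the probability in (c) is at most $C\,\EE[q_n]$ for large $n$, with $C$ universal.

\smallskip
\emph{Step 4. Proof of (c): the exponent.} Let $\beta$ be the limit of $\beta^n$, now parametrized from the circle by capacity, and let $g_t$ be its Loewner maps. Choose $t$ with $e^{-t}=24\theta$. By Koebe's theorem, $\beta[0,t]$ avoids $B_{6\theta}$. Let $\omega(z)$ be the harmonic measure of $\partial B_1$ in $B_1\setminus\beta[0,t]$ seen from $z$. By (a), Lemma \ref{lem:walk}, \eqref{eq:beurling} and Harnack's inequality,
\[
 \limsup_n\EE[q_n]\le\EE\Big[\sup_{B_{3\theta}}\omega\Big]\le3\,\EE[\omega(0)]=\frac3{2\pi}\int_0^{2\pi}\EE|g_t'(e^{ix})|\,dx.
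\]
It remains to bound the derivative, for which we recall the computation of \cite{LSW2}. The angle $\Theta_t\in(0,2\pi)$ between $g_t(e^{ix})$ and the driving point satisfies, for a standard Brownian motion $W$,
\[
 d\Theta_t=\cot(\Theta_t/2)\,dt+\sqrt2\,dW_t,\qquad\partial_t\log|g_t'(e^{ix})|=-\frac1{2\sin^2(\Theta_t/2)}.
\]
The function $F(y):=\sin(y/2)+\eps$ satisfies
\[
 F''+\cot(y/2)F'-\frac F{2\sin^2(y/2)}=-\frac34\sin(y/2)-\frac\eps{2\sin^2(y/2)}\le-\Big(\frac34-\eps\Big)F.
\]
Hence $e^{(3/4-\eps)t}|g'_t(e^{ix})|F(\Theta_t)$ is a non-negative supermartingale. Since $\eps\le F\le2$, we get $\EE|g_t'(e^{ix})|\le2\eps^{-1}e^{-(3/4-\eps)t}$. This proves (c).
\end{proof}

\appendix
\section{Loop-erased walk along a sequence of graphs}\label{app}

In \cite[Theorem 1.1]{YY} the networks are rescalings $\delta_nG$ of one irreducible, locally finite plane graph $G$, along a sequence $\delta_n\to0$. The hypothesis and the conclusion are those of Theorem \ref{thm:YY}. Their loop erasure is that of the reversed walk, which has the same law up to orientation.

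The general case reduces to this one by nesting the graphs. Move the vertex of $G_n$ at $0$ slightly, to a point $o_n$, so that the origin lies in a face adjacent to $o_n$. We construct $G$ and $\delta_n$ inductively. Choose $\delta_n\le\delta_{n-1}/2$ so small that the part of $G$ constructed so far, multiplied by $\delta_n$, lies in this face and within distance $1/n$ of $o_n$. Add $\delta_n^{-1}G_n$ to $G$. Join $\delta_n^{-1}o_n$ to a boundary vertex of $\delta_{n-1}^{-1}G_{n-1}$ by a single short polygonal path in the face, outside the disc of radius $\delta_{n-1}^{-1}$.

In $\overline B_1$, the network $\delta_nG$ is then $G_n$ with a pendant piece attached at $o_n$. This piece contains the origin and its diameter tends to zero. It changes the walk and its loop erasure only inside a vanishing neighbourhood of $0$. Therefore the result of \cite{YY} for $\delta_nG$ gives Theorem \ref{thm:YY}.

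\begin{thebibliography}{99}
\small
\bibitem{AB} M. Aizenman and A. Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999).
\bibitem{ABNW} M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson, Scaling limits for minimal and random spanning trees in two dimensions, \emph{Random Structures Algorithms} 15 (1999).
\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, On optimal matchings, \emph{Combinatorica} 4 (1984).
\bibitem{AGT} L. Ambrosio, F. Glaudo and D. Trevisan, On the optimal map in the 2-dimensional random matching problem, \emph{Discrete Contin. Dyn. Syst.} 39 (2019).
\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan, A PDE approach to a 2-dimensional matching problem, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan, Exact asymptotics for the 2D Euclidean random matching problem, arXiv:2609.08717.
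\bibitem{Be} V. Beffara, The dimension of the SLE curves, \emph{Ann. Probab.} 36 (2008).
\bibitem{BG} A. Bou-Rabee and E. Gwynne, Random walk on sphere packings and Delaunay triangulations in arbitrary dimension, arXiv preprint (2024).
\bibitem{CGPT} E. Caglioti, M. Goldman, F. Pieroni and D. Trevisan, Subadditivity and optimal matching of unbounded samples, arXiv preprint (2024).
\bibitem{CFGMPS} S. Caracciolo, R. Fabbricatore, M. Gherardi, R. Marino, G. Parisi and G. Sicuro, Criticality and conformality in the random dimer model, \emph{Phys. Rev. E} 103 (2021).
\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, \emph{Phys. Rev. E} 90 (2014).
\bibitem{CSS} S. Caracciolo, G. Sicuro and A. Sportiello, Spanning trees in the Assignment Problem: two theorems and two conjectures, arXiv:2608.22308.
\bibitem{EGH} R. Eymard, T. Gallou\"et and R. Herbin, Finite volume methods, in \emph{Handbook of Numerical Analysis} VII, North-Holland (2000).
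\bibitem{FeMi} T. Feder and M. Mihail, Balanced matroids, \emph{Proc. 24th ACM STOC} (1992).
\bibitem{Fe} S. Feng, Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher, arXiv:2610.14304.
\bibitem{FM} S. Feng and G. Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597.
\bibitem{Fi} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, EMS (2017).
\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{GHO} M. Goldman, M. Huesmann and F. Otto, Quantitative linearization results for the Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{GJN} O. Gurel-Gurevich, D. C. Jerison and A. Nachmias, The Dirichlet problem for orthodiagonal maps, \emph{Adv. Math.} 374 (2020).
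\bibitem{HMO} M. Huesmann, F. Mattesini and F. Otto, There is no stationary cyclically monotone Poisson matching in 2d, \emph{Probab. Theory Related Fields} 187 (2023).
\bibitem{Ke} R. Kenyon, The asymptotic determinant of the discrete Laplacian, \emph{Acta Math.} 185 (2000).
\bibitem{KMT} J. Kitagawa, Q. M\'erigot and B. Thibert, Convergence of a Newton algorithm for semi-discrete optimal transport, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{LSW2} G. F. Lawler, O. Schramm and W. Werner, Values of Brownian intersection exponents II: plane exponents, \emph{Acta Math.} 187 (2001).
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, \emph{Ann. Probab.} 32 (2004).
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press (2016).
\bibitem{Ma} R. Masson, The growth exponent for planar loop-erased random walk, \emph{Electron. J. Probab.} 14 (2009).
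\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer (1992).
\bibitem{RS} S. Rohde and O. Schramm, Basic properties of SLE, \emph{Ann. of Math.} 161 (2005).
\bibitem{Sch} O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, \emph{Israel J. Math.} 118 (2000).
\bibitem{Wi} D. B. Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. 28th ACM STOC} (1996).
\bibitem{Xu} Y. Xu, Random matching between distinct distributions in two dimensions, arXiv:2610.40509.
\bibitem{YY} A. Yadin and A. Yehudayoff, Loop-erased random walk and Poisson kernel on planar graphs, \emph{Ann. Probab.} 39 (2011).
\end{thebibliography}

\end{document}
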